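\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\link}{\operatorname{link}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\CZ}{\operatorname{CZ}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\jtil}{\widetilde J}

\begin{document}

\title[Sections for weakly convex Reeb flows]{Global surfaces of section with prescribed boundary for weakly convex Reeb flows}
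\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Reeb flows on the tight three-sphere whose periodic orbits have Conley--Zehnder index at least two, those of index two being pairwise unlinked unknots with self-linking number $-1$. If such a flow has a disk-like open book of global surfaces of section, then a link of periodic orbits binds an open book of global surfaces of section exactly when it links every orbit of index two. Without the disk, and with hypotheses only up to the action of the link, the same criterion holds for quasipositive links, and quasipositivity is necessary. No genericity is assumed.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\lambda_0$ be the standard contact form on the unit sphere $S^3\subset\C^2$ and let $\xi_0=\ker\lambda_0$. We consider contact forms $\lambda=f\lambda_0$ with $f>0$ smooth. Periodic Reeb orbits are oriented by the flow. Their Conley--Zehnder index is computed in a global frame of $\xi_0$, and is extended lower semicontinuously to degenerate orbits. A simple orbit which is unknotted and has self-linking number $-1$ is called a \emph{Hopf orbit}.

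Any finite set of fibres of the Hopf fibration bounds a global surface of section for the Reeb flow of $\lambda_0$. Hryniewicz, Salom\~ao and Siefring \cite{HSS} proved the same for any finite set of Hopf orbits of a \emph{dynamically convex} form, that is, a form all of whose periodic orbits have index at least $3$. Recently Hryniewicz and Salom\~ao \cite[Theorem~1.3]{HS26} removed the restriction on the knot types. Both results forbid orbits of index $2$, whatever their period. Such orbits appear as soon as the energy of a Hamiltonian system passes a saddle-centre value. In this paper we allow them, and we also give a criterion that assumes nothing about long orbits.

\begin{definition}
A periodic orbit of index $2$ is called a \emph{Lyapunov orbit}. Given $C\in(0,+\infty]$, we say that $\lambda$ satisfies $(W_C)$ if every periodic orbit of period at most $C$ has index at least $2$, and the Lyapunov orbits of period at most $C$ are Hopf orbits with pairwise linking numbers zero.
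\end{definition}

Forms with all indices at least $2$ are called weakly convex. The conditions on Lyapunov orbits in $(W_C)$ are among those used in \cite{dPHKS} to construct transverse foliations.

Let $L$ be a nonempty link of periodic orbits. We say that $L$ \emph{links} a Lyapunov orbit $Y$ if $\link(Y,L\setminus Y)>0$. We say that $L$ \emph{binds} if it is the oriented binding of an open book whose pages are global surfaces of section, and the linearised flow along each component of $L$ has positive rotation number relative to the pages. Here is our first result.

\begin{theorem}\label{main1}
Suppose that $\lambda$ satisfies $(W_\infty)$ and that some Hopf orbit links every Lyapunov orbit. Then any two distinct simple periodic orbits have nonnegative linking number, and a link of periodic orbits binds if, and only if, it links every Lyapunov orbit.
\end{theorem}

Neither $\lambda$ nor its Lyapunov orbits need be nondegenerate. By Theorem~\ref{main2} below, the assumption on the Hopf orbit says that some orbit binds with disk-like pages. A dynamically convex form has a Hopf orbit \cite{convex} and no Lyapunov orbit. Theorem~\ref{main1} therefore contains \cite[Theorem~1.1]{HSS} and the existence of open books in \cite[Theorem~1.3]{HS26}. Neither result is used in the proof.

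\begin{remark}
Consider a level $H=E>1$ of $H=\frac12(p_1^2+p_2^2)+(q_1^2-1)^2+\frac12q_2^2$. The circle $Y=\{q_1=p_1=0\}$ is a hyperbolic Hopf orbit with rotation number $1$, and all other periodic orbits have rotation number larger than $1$. The Hopf orbit $\{q_2=p_2=0\}$ links $Y$, so Theorem~\ref{main1} applies. Both alternatives occur: a link binds exactly when one of its components passes from one well of the potential to the other.
\end{remark}

Our second result needs no disk. Call a transverse link \emph{quasipositive} if it bounds an embedded symplectic surface in the symplectisation; see \S\ref{ssec_qp}. The name comes from the relation with quasipositive braids \cite{Rudolph,BO}. Let $\A(L)$ be the sum of the primitive periods of the components of $L$.

\begin{theorem}\label{main2}
Let $L$ be a link of periodic orbits, and suppose that $\lambda$ satisfies $(W_C)$ for $C=\A(L)$. Then $L$ binds if, and only if, it is quasipositive and links every Lyapunov orbit of period at most $\A(L)$.
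\end{theorem}

\begin{corollary}\label{cor}
Suppose that all periodic orbits of period at most $C$ have index at least $3$. Then every link whose components are quasipositive orbits of period at most $C$ binds. This applies in particular to links of Hopf orbits of period at most $C$.
\end{corollary}

Earlier criteria that allow orbits of index $2$ produce sections of genus zero; see \cite{HS11} for disks and \cite{HSW} for planar surfaces. Orbits bounding a symplectic disk are treated in \cite{HSS25}.

We outline the argument. A symplectic surface bounded by $L$ is made pseudo-holomorphic in $\C^2$ and then dragged by one of its points. The idea of deforming such a surface, of any genus, to prove positivity of linking appears in \cite{HS26}, as does closing trajectories in a flow box. In the filling, a curve can only break along orbits no longer than $\A(L)$, which explains the action bound. The point can be dragged freely until it meets a plane asymptotic to a Lyapunov orbit. These planes fill disjoint hypersurfaces, and the linking hypothesis places the initial surface on both sides of each of them. Cusps are handled by the saddle point argument of Shevchishin \cite{Shev}.

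Theorem~\ref{main1} is then proved by a continuity argument in the fibred cone of a braid together with its axis. This cone is studied in \cite{HS26} through sutured embedded contact homology and link Floer homology. We show instead that a class on its boundary is represented by a quasipositive cable. Theorem~\ref{main2} then makes that class fibred, which is impossible.

We have not been able to remove the two remaining hypotheses.

\begin{question}
Does Theorem~\ref{main1} hold for every weakly convex form, with no condition on the Lyapunov orbits and without the Hopf orbit?
\end{question}

The condition on Lyapunov orbits keeps the planes in Lemma~\ref{walls} embedded and disjoint. The Hopf orbit provides the braid axis in Section~\ref{sec1}.

\section{Preliminaries}

\subsection{Periodic orbits, indices and linking numbers}

Let $\rho(P)$ be the rotation number of a periodic orbit $P$ in a global frame. It is normalised so that the Hopf fibres have $\rho=2$, and it satisfies $\rho(P^m)=m\rho(P)$. We use the standard relations
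\[
\CZ(P)\geq3\iff\rho(P)>1,\qquad\qquad \CZ(P)=2\ \Longrightarrow\ \rho(P)=1.
\]
Hence, if all orbits of period at most $C$ have index at least $2$, those of index $2$ are simple.

An \emph{orbit set} is a finite sum of simple orbits with positive integer coefficients. Links are orbit sets, and $\A$ is extended linearly. Define a symmetric bilinear pairing by
\[
\ell(P,Q)=\link(P,Q)\quad(P\neq Q),\qquad\qquad\ell(P,P)=\slk(P)+\rho(P).
\]
For a component $P$ of $L$, the number $\ell(L,P)$ is the rotation number of the linearised flow along $P$ relative to a Seifert surface of $L$. Under $(W_C)$, Lyapunov orbits $Y,Y'$ of period at most $C$ satisfy $\ell(Y,Y')=0$, also when $Y=Y'$. Moreover $L$ links $Y$ exactly when $\ell(L,Y)>0$.

\subsection{Asymptotic cycles}

Let $\mu$ be an ergodic invariant probability measure of the Reeb flow $\phi^t$ which is \emph{aperiodic}, that is, not carried by a periodic orbit. For $\mu$-almost every $p$ take times $T_n\to+\infty$ with $\phi^{T_n}(p)\to p$, and close $\phi^{[0,T_n]}(p)$ with a short arc. The linking numbers of these loops with $L$, divided by $T_n$, converge to a number $\ell(L,\mu)$, which is additive in $L$.

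We call $L$ \emph{nonnegative} if $\ell(L,Q)\geq0$ for every simple orbit $Q$ and $\ell(L,\mu)\geq0$ for every aperiodic ergodic $\mu$. We call $L$ \emph{positive} if all these inequalities are strict.

\begin{theorem}[\cite{Fried,SFS}]\label{sfs}
A positive link binds.
\end{theorem}

This is the implication (iii)$\Rightarrow$(ii) of \cite[Theorem~1.3]{SFS}, combined with the ergodic decomposition. Conversely, a link that binds clearly satisfies $\ell(L,Q)>0$ for every simple orbit $Q$.

\subsection{Quasipositive links}\label{ssec_qp}

A positively transverse link $T$ is \emph{quasipositive} if there is a properly embedded symplectic surface in $(\R\times S^3,d(e^a\lambda))$ on which $a$ is bounded below, and which coincides with $\R\times T$ for large $a$. This depends only on the contact structure.

Near a transverse knot there are coordinates $(t,\zeta)\in\R/2\pi\Z\times\C$ in which $\xi_0$ is the kernel of $\lambda_*=dt+\frac12|\zeta|^2\,d\arg\zeta$. The \emph{$(b,n)$-cable} of the knot is the link $\{\zeta^b=\epsilon e^{int}\}$ with $\epsilon>0$ small.

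\begin{lemma}\label{qp}
\begin{itemize}
\item[(i)] Quasipositivity is invariant under transverse isotopy.
\item[(ii)] Let $F\subset S^3$ be a compact oriented embedded surface with positively transverse boundary. If $d(e^h\lambda)|_F>0$ for some function $h$, then $\partial F$ is quasipositive.
\item[(iii)] Replacing a $(b,n)$-cable in a quasipositive link by the $(b,n')$-cable of the same knot, with $n'>n$, preserves quasipositivity.
\end{itemize}
\end{lemma}

\begin{proof}
The trace of a transverse isotopy is symplectic if the isotopy is run slowly in the variable $a$. This gives (i).

In (ii) the graph of $h$ is symplectic. Adding to $h$ an increasing function of a collar coordinate keeps it symplectic, because $\lambda>0$ along $\partial F$. In this way the graph can be bent up to join $\R\times\partial F$.

For (iii) fix $a_0$ large and insert the smooth surface
\[
\{\zeta^b=\epsilon(e^{n(a+it)}+e^{n'(a+it)}),\ |a|\le a_0\}.
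\]
It is complex for the product complex structure, which is tame near $\zeta=0$. For small $\epsilon$ it is therefore a symplectic cobordism from the first cable to the second.
\end{proof}

A link that binds is quasipositive: apply (ii) to a page, with $h$ increasing towards the boundary in a collar. Hopf orbits are quasipositive, because they are transversely isotopic to Hopf fibres \cite{Eli}.

\subsection{Changing the rotation number of an orbit}

\begin{lemma}\label{modify}
Let $P$ be a simple orbit with $\rho(P)>1$, and let $C<\infty$. There are arbitrarily small neighbourhoods $U$ of $P$ and contact forms $\lambda'$ for $\xi_0$ with the following properties. The form $\lambda'$ equals $\lambda$ outside $U$ and has $P$ as an orbit with the same period. Every orbit of $\lambda'$ of period at most $C$ which meets $U$ has index at least $3$. Moreover, either one of the following can be arranged.
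\begin{itemize}
\item[(a)] The new rotation number of $P$ is irrational and smaller than $\rho(P)$.
\item[(b)] Near $P$, in coordinates $(t,\zeta)$, the new flow is a rigid rotation making $w$ turns in each period of $P$. Here $w$ is any sufficiently large integer, prescribed independently of $U$ and $C$.
\end{itemize}
\end{lemma}

In particular $(W_C)$ is preserved, and no Lyapunov orbit of period at most $C$ is created.

\begin{proof}
Near $P$ write $\lambda=\lambda_*/G$, where $G=g+\frac12\langle S(t)\zeta,\zeta\rangle+O(|\zeta|^3)$ and $g>0$ is constant. The Reeb field is the contact vector field of $G$ with respect to $\lambda_*$. Its transverse linearisation along $P$ is $\dot\zeta=iS\zeta$, and the rotation number is continuous and monotone in $S$.

For (a) put $G_1=G-c|\zeta|^2$, with $c>0$ chosen so that the rotation number becomes an irrational number in $(1,\rho(P))$. For (b) put $G_1=g+\frac12wg|\zeta|^2$, with $wg\geq\max\|S\|$. In both cases the rotation number $\rho_s$ of $P$ for $(1-s)G+sG_1$ exceeds $1$ for all $s\in[0,1]$.

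Set $G'=G+\chi_\epsilon(G_1-G)$, where $\chi_\epsilon=\chi(\log|\zeta|/\log\epsilon)\in[0,1]$ equals $1$ for $|\zeta|\le\epsilon^2$ and $0$ for $|\zeta|\geq\epsilon$. As $\epsilon\to0$ we have $G'\to G$ in $C^1$, the $C^2$-norms stay bounded, and
\[
|\zeta||d\chi_\epsilon|+|\zeta|^2|\nabla^2\chi_\epsilon|\to0
\]
uniformly. Along an orbit of period at most $C$ that meets $U=\{|\zeta|\le\epsilon\}$, the radius $|\zeta|$ varies by a bounded factor. So $\chi_\epsilon$ is almost a constant $s$ along it, and its linearised flow is close to that of a cover $P^m$ for $(1-s)G+sG_1$. Its rotation number is close to $m\rho_s$, hence larger than $1$ when $\epsilon$ is small.
\end{proof}

\subsection{Pseudo-holomorphic curves}\label{ssec_curves}

Here $\lambda$ is nondegenerate. Put $W=\C^2$ and identify $W\setminus\{0\}$ with $(\R\times S^3,d(e^a\lambda))$. Fix an $\R$-invariant almost complex structure $\jtil$ which sends $\partial_a$ to the Reeb field and is $d\lambda$-compatible on $\xi_0$. We choose it generically, so that somewhere injective curves other than trivial cylinders have index at least $1$ \cite{Dragnev}.

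A tame almost complex structure $J$ on $W$ is \emph{admissible} if it equals $\jtil$ outside a compact set. Convergence $J_n\to J$ means smooth convergence, with all $J_n$ equal to $\jtil$ outside one compact set.

A \emph{curve} is a connected, somewhere injective, finite-energy $J$-holomorphic curve $u$ in $W$. All its punctures are positive. Their asymptotic limits add up to an orbit set $\partial u$, and $\A(\partial u)$ is called the action of $u$.

Let $u_n$ be $J_n$-curves of bounded genus with $\partial u_n=\beta$, where $J_n\to J$. By \cite{SFT} a subsequence converges to a building. It has a main level in $W$, possibly empty, and upper levels in $\R\times S^3$. The nonconstant components of the main level cover curves $v_i$ with degrees $m_i$. We call the $v_i$ the \emph{limit curves}; their genus obeys the same bound. If $u_n(z_n)\to p\in W$, then $p$ lies on a limit curve. If $u_n(z_n)=(a_n,q)$ with $a_n\to+\infty$, then a nonconstant component of an upper level meets $\R\times\{q\}$.

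Let $\beta=\beta_0,\beta_1,\dots,\beta_r=\sum m_i\partial v_i$ be the orbit sets between consecutive levels, and let $Q$ be a simple orbit. Call a nonconstant component \emph{nontrivial} if it does not cover a trivial cylinder. Then
\begin{equation}\label{mono}
\A(\beta_{j-1})\geq\A(\beta_j),\qquad\qquad\ell(\beta_{j-1},Q)\geq\ell(\beta_j,Q).
\end{equation}
The first inequality is strict if the level has a nontrivial component. The second is strict if a nontrivial component meets $\R\times Q$.

To see the second, note that the linking numbers with $Q$ of high and low slices of a nontrivial component differ by its intersection number with $\R\times Q$. An end at $Q^m$ with asymptotic winding $k$ has linking number $m\slk(Q)+k$ with $Q$. By \cite{props2}, $k\le m\rho(Q)$ at positive ends and $k\geq m\rho(Q)$ at negative ends.

We recall some facts from \cite{Wendl}; see also \cite{HLS}. Let $u$ have genus $h$ and asymptotic limits $x_1,\dots,x_n$. Let $Z$ be the total order of the zeros of $du$. Then
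\[
\ind(u)=2h-2+n+\sum\CZ(x_i).
\]
The tangent line of $u$ extends smoothly across the critical points. The normal bundle $N_u$ carries a Cauchy--Riemann type operator $D^N$ of index $\ind(u)-2Z$. The curve is regular exactly when $D^N$ is onto. In that case $\ker D^N$ consists of the normal parts of the tangent vectors to the moduli space.

Consider a Cauchy--Riemann type operator of index $i$ on a line bundle over the domain of $u$, with $n_0$ even punctures. A nonzero element of its kernel has at most $\frac12(i-2+2h+n_0)$ zeros. Put $\kappa(u)=\sum\lceil\CZ(x_i)/2\rceil$. Applied to the adjoint of $D^N$, this count gives, for nonzero solutions $\psi$ of the adjoint equation,
\begin{equation}\label{zeros}
\#\psi^{-1}(0)\le\begin{cases}Z-\kappa(u)&\text{if $\psi$ has no pole,}\\ Z-\kappa(u)+1&\text{if $\psi$ has one simple pole.}\end{cases}
\end{equation}

\section{Proof of Theorem~\ref{main1}}\label{sec1}

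Pseudo-holomorphic curves enter through the following statement, which is proved in Section~\ref{sec2}.

\begin{theorem}\label{input}
Let $\lambda$ satisfy $(W_C)$ with $C<\infty$. Every quasipositive link $L$ of periodic orbits with $\A(L)\le C$ is nonnegative. It is positive if it links every Lyapunov orbit of period at most $C$.
\end{theorem}

Assume the hypotheses of Theorem~\ref{main1}, and let $\gamma$ be the given Hopf orbit. It is not a Lyapunov orbit, since it would not link itself. By Theorem~\ref{input}, $\gamma$ is positive and every Lyapunov orbit is nonnegative. In particular $\gamma$ binds, and the pages are disks because $\gamma$ is unknotted.

\begin{proposition}\label{allqp}
Every link $L$ of periodic orbits which contains neither $\gamma$ nor a Lyapunov orbit is quasipositive.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main1} from Proposition~\ref{allqp}]
Every simple orbit is now quasipositive, hence nonnegative. This proves the first assertion. The linking condition is necessary for a link to bind, as noted after Theorem~\ref{sfs}.

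Conversely, let $L$ link every Lyapunov orbit. If $\gamma\subset L$, then $L$ is a sum of a positive and a nonnegative link. Otherwise delete the Lyapunov orbits from $L$. This does not change the pairing with any Lyapunov orbit, so the remaining link is nonempty and still links all of them. It is positive by Proposition~\ref{allqp} and Theorem~\ref{input}. In both cases $L$ is positive, and Theorem~\ref{sfs} applies.
\end{proof}

We turn to Proposition~\ref{allqp}. Identify the open book of $\gamma$ with the standard one. In coordinates $z_0=|z_0|e^{i\varphi}$ and $z_1=\sqrt{2I}e^{i\theta}$ we then have $\gamma=\{I=0\}$, the pages are the levels of $\theta$, and $\lambda_0=(\frac12-I)d\varphi+Id\theta$. The link $L$ is a closed braid with $k=\link(L,\gamma)$ strands.

Let $\chi(I)$ be nondecreasing, equal to $I$ near $0$ and equal to $1$ outside a thin tube around $\gamma$. Put $\lambda_K=\lambda_0+K\chi\,d\theta$. For large $K$, the usual proof of Giroux's uniqueness theorem \cite{Etnyre} joins $\lambda$ to $\lambda_K$ through contact forms: first along $\lambda+t\chi\,d\theta$, $0\le t\le K$, and then linearly. The link $\gamma\cup L$ stays positively transverse along this path. We may therefore use $\lambda_K$ to test the quasipositivity of $L$ and of cables of $\gamma\cup L$. If $k=1$, then $L$ is a Hopf orbit and we are done. Assume $k\geq2$.

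Let $M$ be the complement of this tube and of thin tubes around $L$. Define $x,y\in H^1(M;\Z)$ by $x=\link(\cdot,\gamma)$ and $y=\link(\cdot,L)$. The class $x$ is represented by the fibration $\theta$, whose fibre has negative Euler characteristic.

By Thurston \cite[Theorems~3 and~5]{Thurston}, the classes of closed $1$-forms that are nonsingular on $M$ and on $\partial M$ form a union of open cones over top-dimensional faces of the norm ball. Let $\T$ be the cone containing $x$. It is rational polyhedral, and no class in $\partial\T$ is represented by such a form. On $\overline\T$ the Thurston norm equals minus the Euler class of the fibration $\theta$.

\begin{lemma}\label{cable}
Let $z=jx+by\in\overline\T$ with integers $j\geq0$ and $b\geq1$. Replace each component of $L$ by its $(b,n)$-cable. Replace $\gamma$ by its $(j,n')$-cable if $j>0$, and delete it if $j=0$. The resulting link is quasipositive whenever $n$ and $n'$ are large enough.
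\end{lemma}

\begin{proof}
Represent $z$ by an incompressible norm-minimising surface $F$ without closed components, whose boundary on each torus consists of parallel, equally oriented curves. Write $\partial F=\partial_\gamma F\cup\partial_LF$.

Around a component $P$ of $L$, the boundary is a braid with $b$ strands along which $\theta$ has degree $b\link(P,\gamma)>0$. Around $\gamma$ it has class $(j,-bk)$ in the coordinates $(\varphi,\theta)$. So we can take $\partial F$ transverse to the pages. Near $\partial_\gamma F$ we can take $F$ to consist of annuli tangent to $\partial_I$ and to $j\partial_\varphi-bk\partial_\theta$.

By \cite[Theorem~4]{Thurston} we may assume that all critical points of $\theta|_F$ are saddles. We put them on distinct levels. Let $s_+$ and $s_-$ count the saddles at which the orientations of $F$ and of the page agree and disagree, respectively. Then $\chi(F)=-s_+-s_-$, while the Euler class takes the value $-s_++s_-$ on $z$. These numbers are equal because $z\in\overline\T$. Hence $s_-=0$, and $d\lambda_0|_F>0$ at every saddle.

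Choose an area form $\Omega$ on $F$ and define $V$ by $i_V\Omega=d\theta$. This vector field is tangent to the levels of $\theta$. It enters $F$ along $\partial_\gamma F$ and exits along $\partial_LF$.

We claim that $V$ has no closed orbit. Otherwise there is one at a regular level, and it bounds a disk in the page. Each puncture of the page by $L$ is the endpoint of an arc of the same level, and this arc starts on $\partial_\gamma F$. So the disk contains no puncture. By incompressibility the closed orbit bounds a disk in $F$. This is impossible, because $V$ has only saddles.

It follows that $V$ has no homoclinic loop either, since such a loop has closed orbits on one side. Thus $V$ is gradient-like \cite{Smale}. There is a function $h$ on $F$, minimal along $\partial_\gamma F$, such that $dh\wedge d\theta=dh(V)\Omega$ is positive away from the saddles. Flatten $h$ so that it is constant on a thin collar of $\partial_\gamma F$.

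On the annuli near $\gamma$, and on their extensions into the tube, we have for every $K\geq0$
\begin{equation}\label{helicoid}
d\lambda_K(-\partial_I,\ j\partial_\varphi-bk\partial_\theta)=j+bk(1+K\chi')>0.
\end{equation}
So $dh\wedge d\theta\geq0$ on $F$, and $d\lambda_0|_F>0$ wherever equality holds. On $F$ we have
\[
e^{-\epsilon h}d(e^{\epsilon h}\lambda_K)=d\lambda_0+\epsilon\,dh\wedge\lambda_0+\epsilon K\,dh\wedge d\theta .
\]
This is positive if we choose first $\epsilon$ small and then $K$ large. For large $K$ the braid $\partial_LF$ is also positively transverse, and it shrinks through transverse links to a cable of $L$.

Extend the annuli towards $\gamma$, keeping $h$ constant. Positivity persists by \eqref{helicoid}. If $j=0$, they close up to meridian disks. If $j>0$, stop them so close to $\gamma$ that their boundary is a positively transverse cable. Parts (ii) and (iii) of Lemma~\ref{qp} complete the proof.
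\end{proof}

\begin{proof}[Proof of Proposition~\ref{allqp}]
If $y\in\overline\T$, apply Lemma~\ref{cable} with $(j,b)=(0,1)$. A $(1,n)$-cable is transversely isotopic to its core, so $L$ is quasipositive.

Suppose that $y\notin\overline\T$. The segment from $x$ to $y$ meets $\partial\T$ at a rational point. Hence $z=jx+by\in\partial\T$ for some integers $j,b\geq1$. Put $C=j\A(\gamma)+b\A(L)$. Apply Lemma~\ref{modify}(b), with $w$ large, to each component of $\gamma\cup L$. We obtain a form $\lambda'$ which satisfies $(W_C)$.

Let $L'$ consist of the $(j,jw)$-cable of $\gamma$ and the $(b,bw)$-cables of the components of $L$, taken inside the rigidly rotating tubes. This is a link of periodic orbits of $\lambda'$ with $\A(L')=C$. It is quasipositive by Lemma~\ref{cable}.

A Lyapunov orbit $Y$ of $\lambda'$ of period at most $C$ is a Lyapunov orbit of $\lambda$ which avoids the tubes. Since $Y$ is nonnegative for $\lambda$,
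\[
\link(L',Y)=j\link(\gamma,Y)+b\link(L,Y)>0.
\]
By Theorems~\ref{input} and~\ref{sfs}, $L'$ binds for $\lambda'$.

Remove from $S^3$ open invariant solid tori around the components of $\gamma\cup L$ which together contain $L'$. What is left is a copy of $M$ on whose boundary the flow is tangent. The open book of $L'$ restricts to a map $M\to S^1$ in the class $z$, with positive derivative along the flow. Its differential is nonsingular on $M$ and on $\partial M$. This contradicts $z\in\partial\T$.
\end{proof}

\section{Proof of Theorem~\ref{main2}}\label{sec2}

Necessity in Theorem~\ref{main2} was observed after Theorem~\ref{sfs} and Lemma~\ref{qp}. Sufficiency follows from Theorems~\ref{input} and~\ref{sfs}. So does Corollary~\ref{cor}, since each component of the link is positive. It remains to prove Theorem~\ref{input}.

Fix $C<\infty$, and call an orbit \emph{short} if its period is at most $C$.

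\begin{proposition}\label{nondeg}
Let $\lambda$ be nondegenerate and satisfy $(W_C)$. Let $L$ be a quasipositive link of periodic orbits with $\A(L)\le C$, and let $Q$ be a simple orbit.
\begin{itemize}
\item[(i)] $\ell(L,Q)\geq0$.
\item[(ii)] Suppose that $L$ links every short Lyapunov orbit, and that $Q$ is not short or has irrational rotation number. Then $\ell(L,Q)>0$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{input} from Proposition~\ref{nondeg}]
\emph{Step 1: degenerate forms.} We show that (i) holds without nondegeneracy, and that so does (ii) when $Q\not\subset L$. Choose nondegenerate forms $\lambda_n\to\lambda$ in $C^\infty$ which have $L\cup Q$ as periodic orbits with the same periods.

Short orbits of $\lambda_n$ subconverge to short orbits of $\lambda$, and the index is lower semicontinuous. So for large $n$ the short orbits of $\lambda_n$ have index at least $2$. Those of index $2$ subconverge to Lyapunov orbits of $\lambda$, and hence are Hopf orbits.

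Suppose that two distinct orbits of $\lambda_n$ converge to the same Lyapunov orbit $Y$. Their normalised difference subconverges to a periodic solution of the linearised equation along $Y$, which winds $\rho(Y)=1$ times. Their linking number is therefore $\slk(Y)+1=0$ for large $n$. It follows that $(W_C)$ and the linking hypothesis on $L$ pass to $\lambda_n$.

If $\rho(Q)$ is irrational, then $Q$ is elliptic for $\lambda_n$, so its rotation number is again irrational. Apply the proposition to $\lambda_n$ and let $n\to\infty$. When $Q\not\subset L$, the number $\ell(L,Q)$ does not depend on $n$.

\emph{Step 2: periodic orbits.} We now know that $\ell(L,Q)\geq0$ for every $Q$. Assume the linking hypothesis. Then strict inequality is known unless $Q$ is short and $\rho(Q)>1$. In that case apply Lemma~\ref{modify}(a) to $Q$, and let $\ell'$ be the pairing of the new form. If $Q\not\subset L$, then $\ell(L,Q)=\ell'(L,Q)>0$. If $Q\subset L$, then $\ell(L,Q)>\ell'(L,Q)\geq0$.

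\emph{Step 3: aperiodic measures.} Let $\mu$ be aperiodic and ergodic, and let $p$ be a non-periodic point of its support. Take an open transverse disk $D$ of small radius $r$ centred at $p$, tangent to $\xi_0$ at $p$. We require that $D$ miss $L$ and that $\phi^t(D)\cap D=\emptyset$ for $0<t\le C+1$. On the flow box $[0,1]\times D$ we have $\lambda=ds+\lambda|_D$, with $\lambda|_D=O(r)$.

Suppose that $q\in D$ first returns to $D$ at $q'$. Choose a Hamiltonian $H_s$, compactly supported in $(0,1)\times D$, whose flow carries $q'$ to $q$ along a segment. We can arrange $|H_s|+|dH_s|=O(r)$, uniformly in $q$ and $q'$.

For small $r$ the forms $\lambda+tH_s\,ds$, $0\le t\le1$, are contact. With a suitable sign convention, the Reeb flow of $\lambda'=\lambda+H_s\,ds$ crosses the box along the Hamiltonian isotopy. By Gray's theorem, an isotopy supported in the box carries $\ker\lambda'$ to $\xi_0$.

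No short orbit of $\lambda$ or of $\lambda'$ meets the box, so $\lambda'$ and $L$ satisfy the same hypotheses as $\lambda$ and $L$. The trajectory from $q$ to $q'$ closes up to an orbit of $\lambda'$ which is not short. Apply Step~1 to this orbit. We find that every first return to $D$, closed up in $D$, has nonnegative linking number with $L$. Under the linking hypothesis this number is at least $1$.

The box has positive measure, so $\mu$-almost every trajectory returns to $D$ with positive frequency. Hence $\ell(L,\mu)\geq0$, with strict inequality under the linking hypothesis.
\end{proof}

From now on $\lambda$ is as in Proposition~\ref{nondeg}, and all curves have action at most $C$. A curve $u$ is a \emph{wall} if $\partial u$ is a single Lyapunov orbit, and is \emph{free} otherwise. By $(W_C)$, walls have $\kappa=1$ and free curves have $\kappa\geq2$. By \eqref{zeros}, every immersed curve is regular.

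Let $Y$ be a short Lyapunov orbit. Its asymptotic operator has exactly one negative eigenvalue $\nu$ with winding number $1$, and this eigenvalue is simple. The other negative eigenvalues have smaller winding numbers. Fix an eigenvector $e$ for $\nu$.

A simple end at $Y$ is the graph, over a trivial half-cylinder, of a section $e^{\nu s}(c\,e(t)+o(1))$ with $c\in\R$. By \cite{Sie}, the difference of two distinct ends has winding number at most $1$. Equality holds exactly when their coefficients $c$ differ.

The coefficient $c$ is continuous on moduli spaces. Indeed, the section solves a linear equation whose coefficients converge to those of the asymptotic operator, exponentially and uniformly on compact families. The limit defining $c$ is therefore locally uniform.

\begin{lemma}\label{walls}
Let $J$ be admissible.
\begin{itemize}
\item[(i)] Walls are embedded planes, and distinct walls are disjoint. Distinct walls asymptotic to the same orbit have different coefficients $c$.
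\item[(ii)] Let $U_n$ be walls for $J_n\to J$, all asymptotic to $Y$. A subsequence converges either to a wall asymptotic to $Y$, or to a building with empty main level.
\item[(iii)] The walls form a $1$-manifold with no compact component. Their union is a properly embedded hypersurface of $W$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For a wall of genus $h$ with singularity count $\delta\geq0$, the adjunction formula reads $-1=\slk(Y)=2h-1+2\delta$. So $h=\delta=0$. The intersection number of two distinct walls is the linking number of their high slices. It is zero if their asymptotic limits differ. Otherwise it equals $\slk(Y)$ plus the winding number of the difference of the ends, and so is at most zero. Positivity of intersections gives the remaining assertions.

(ii) If the limit has an upper level, the top level is a nontrivial sphere with one positive puncture at $Y$ and $m$ negative punctures. It is somewhere injective because $Y$ is simple. Its index is at most $(m-1)+2-2m=1-m$. By the choice of $\jtil$ we get $m=0$, so nothing lies below it.

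(iii) Walls are regular and have index $1$. By the zero count in \S\ref{ssec_curves}, a nonzero element of $\ker D^N$ vanishes nowhere. The evaluation map on marked walls is therefore an immersion. It is injective by (i) and proper by (ii). Finally, $c$ is continuous and injective on each component of the space of walls, so no component is a circle.
\end{proof}

The next lemma is needed because limits of immersed curves can have cusps. Its proof adapts Shevchishin's argument for closed curves \cite{Shev}.

\begin{lemma}\label{open}
Let $J$ be admissible.
\begin{itemize}
\item[(i)] If $u$ is immersed and free, the curves near $u$ cover a neighbourhood of each point of $u$.
\item[(ii)] Let $V\subset W$ be open and relatively compact. There are admissible $J'$ arbitrarily close to $J$, and equal to $J$ outside $V$, with the following property. For some set $E\subset V$ of Hausdorff dimension at most $2$, the curves near any free $J'$-curve $u$ cover a neighbourhood of each point of $u$ in $V\setminus E$.
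\end{itemize}
\end{lemma}

\begin{proof}
Let $u$ be regular, and let $\ev$ be the evaluation map on the moduli space of curves with one marked point.

We will use tangential deformations. Let $X$ be a vector field on the domain, supported near a point where $du$ vanishes to order $k\geq0$. Suppose $X$ is holomorphic near that point, with a pole of order at most $k$. The differential $du$ is holomorphic for the complex linear part of the linearised operator \cite{Shev,Wendl}, so $du(X)$ is smooth. Together with the variation of complex structure given by $\bar\partial X$, it solves the linearised equation.

In particular, the image of $d\ev$ at $(u,z)$ contains the tangent line of $u$ at $z$. So $\ev$ fails to be a submersion exactly when some nonzero covector $\eta$ on $N_u|_z$ annihilates $\sigma(z)$ for all $\sigma\in\ker D^N$. Equivalently, there is a solution of
\begin{equation}\label{adjoint}
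(D^N)^*\psi=\eta\,\delta_z .
\end{equation}
Such a $\psi$ has a simple pole at $z$. If $u$ is free, \eqref{zeros} shows that $\psi$ has at most $Z-1$ zeros. For $Z=0$ this is impossible, which proves (i).

\emph{Dimension count.} Let $J'$ vary in a Banach manifold of smooth perturbations of $J$ supported in $\overline V$. Consider the universal moduli space of curves which meet $V$. Each of these has an injective point in $V$.

On this space, the holomorphic jets at finitely many distinct points define a submersion \cite{Shev,Oh}. The proof is unaffected by the punctures or by the restriction on the support: an element of the cokernel solves the adjoint equation away from these points and vanishes on an open set.

It follows that the curves with exactly $r$ critical points, of prescribed orders with sum $Z$, form a stratum whose projection to the space of $J'$ has index $\ind(u)-4Z+2r$. At a critical point of order one we have, in coordinates,
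\[
u(t)=v_2t^2+v_3t^3+O(|t|^4),\qquad v_2\neq0.
\]
Call it an \emph{ordinary cusp} if $v_3\notin\C v_2$. Requiring that it is not ordinary lowers the index by $2$. We stratify according to this condition as well.

Add to the data a point $z$ with $u(z)\in V$, and a nonzero solution $(\psi,\eta)$ of \eqref{adjoint} up to scale. On each stratum $N_u$ and $D^N$ vary smoothly, and we claim that \eqref{adjoint} is cut out transversally.

Indeed, we can vary $J'$ near an injective point in $V$ without changing it along $u$. By choosing the normal derivative of the variation, we add to $D^N$ an arbitrary zeroth order term $B$ supported near that point. An obstruction to transversality would be a nonzero $\sigma\in\ker D^N$, with $\sigma(z)=0$, such that $\int\langle\psi,B\sigma\rangle=0$ for all $B$. No such $\sigma$ exists, because $\psi$ and $\sigma$ have isolated zeros.

By the Sard--Smale theorem, for generic $J'$ all curves meeting $V$ are regular, and the triples $(u,z,[\psi])$ form countably many manifolds. The operator $D^N$ restricted to sections vanishing at $z$ has index $\ind(u)-2Z-2$. So, when $z$ is not a critical point, these manifolds have dimension at most
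\[
(\ind(u)-4Z+2r)+2-(\ind(u)-2Z-2)-1=3-2(Z-r).
\]
The dimension drops by $2$ if $z$ is a critical point, and also if some critical point of order one is not ordinary. Thus it is at most $1$, unless all critical points are ordinary cusps and $z$ is not one of them.

Let $E$ be the union of two sets. The first is the image under $\ev$ of the manifolds of dimension at most $1$. The second is the image of the points of the $3$-dimensional manifolds at which $\ev$ has rank at most $2$. By \cite[3.4.3]{Federer}, $E$ has Hausdorff dimension at most $2$.

If the evaluation map on the full moduli space has corank $2$ at $(u,z)$, there is a circle of choices of $[\psi]$, and so $u(z)\in E$. It remains to treat the case where the corank is $1$, all critical points are ordinary cusps, and $z$ is not one of them.

\emph{The second derivative.} Since $\psi$ has at most $Z-1$ zeros, it is nonzero at some cusp. Let $t$ be a holomorphic coordinate centred there. For $s\in\C$, let $X$ equal $st^{-1}\partial_t$ near the cusp, cut off inside a small disk that contains neither $z$ nor another cusp.

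By regularity there is a path of curves $u_\tau$ with $u_0=u$ and $\partial_\tau u_\tau|_{\tau=0}=v:=du(X)$. Since $v(z)=0$, this direction lies in $\ker d\ev$.

Away from the cusp, precompose $u_\tau$ with the flow of $-X$ for time $\tau$. The resulting path has vanishing first derivative at $\tau=0$. Its second derivative therefore solves the linearised equation, and the normal part $\sigma$ of the second derivative satisfies $D^N\sigma=0$ away from the cusp. Near $z$ and near the punctures the path has not been changed.

In coordinates near the cusp, this second derivative equals $\partial^2_\tau u_\tau|_{\tau=0}-X\cdot v$. The first term is smooth. The section $v$ is smooth and equals $2sv_2+3stv_3+O(|t|^2)$. Hence
\[
\sigma=-3s^2t^{-1}v_3^\perp+O(1),
\]
where $v_3^\perp\neq0$ is the normal part of $v_3$. Green's formula for $\psi$ and $\sigma$ now gives
\[
\eta(\sigma(z))=\operatorname{Re}(c_0s^2),
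\]
with $c_0\neq0$ because $\psi$ does not vanish at the cusp.

The left-hand side is the intrinsic second derivative of $\ev$ in the direction $v$, and it takes both signs. In suitable coordinates $\ev$ has the form $(p,q)\mapsto(p,g(p,q))$ with $p\in\R^3$ and $g(0,0)=0$. We have shown that $g(0,\cdot)$ takes both signs arbitrarily close to $0$. By the intermediate value theorem, the image of every neighbourhood of $(u,z)$ contains a neighbourhood of $u(z)$.
\end{proof}

Call a collection $\E$ of orbit sets of action at most $C$ \emph{closed} if the following holds. Whenever a sequence of curves with $\partial u_n\in\E$ converges to a building as in \S\ref{ssec_curves}, every limit curve $v$ satisfies $\partial v\in\E$.

Fix a genus bound. Let $R_J$ be the union of the $J$-curves which obey this bound and satisfy $\partial u\in\E$. Let $N_J\subset R_J$ be the union of the walls among them.

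\begin{lemma}\label{sweep}
Let $\E$ be closed. Suppose that a component $O$ of $W\setminus N_J$ meets an immersed free curve which obeys the genus bound and has $\partial u\in\E$. Then $O\subset R_J$.
\end{lemma}

\begin{proof}
Let $p\in O$. Choose a connected open set $V$, with compact closure in $O$, which contains $p$ and meets the given curve. Let $J'$ be as in Lemma~\ref{open}(ii) and close to $J$.

By Lemma~\ref{walls}(ii), $N_{J'}$ misses $V$. The given curve is regular, so it persists for $J'$. By Lemma~\ref{open}(i), the set $R_{J'}\cap V$ then has interior points.

The set $R_{J'}$ is closed because $\E$ is closed. Its intersection with $V\setminus E$ is open in $V\setminus E$, by Lemma~\ref{open}(ii). Since $E$ has dimension at most $2$, the set $V\setminus E$ is connected and dense in $V$. Hence $V\subset R_{J'}$. Letting $J'\to J$ and using again that $\E$ is closed, we get $p\in R_J$.
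\end{proof}

\begin{lemma}\label{nonneg}
Every curve $u$, for every admissible $J$, satisfies $\ell(\partial u,Q)\geq0$ for all simple orbits $Q$.
\end{lemma}

\begin{proof}
Fix $Q$ and suppose that this fails. There are only finitely many orbit sets of action at most $C$. So among all counterexamples, for all admissible $J$, we can choose $u$ with $\beta=\partial u$ of least action.

Consider any convergent sequence of curves with $\partial u_n=\beta$. By \eqref{mono}, some limit curve $v$ has $\ell(\partial v,Q)<0$. By minimality, $\A(\partial v)\geq\A(\beta)$. Thus $v$ is the only limit curve, it has degree one, $\partial v=\beta$, and no upper level has a nontrivial component.

If $u$ is a wall, Lemma~\ref{walls}(ii) and (iii) give a sequence of walls whose limit has empty main level. This is a contradiction.

So $u$ is free, the collection $\E=\{\beta\}$ is closed, and $N_J=\emptyset$. In the universal moduli space used in Lemma~\ref{open}, non-immersed curves lie in strata of positive codimension. After changing $J$ and $u$ slightly, we may therefore assume that $u$ is immersed. Lemma~\ref{sweep} then gives $R_J=W$.

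Choose $q\in S^3$ on no short orbit, and take curves with $\partial u_n=\beta$ through points $(a_n,q)$ with $a_n\to+\infty$. Their limit has a nontrivial component in an upper level. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nondeg}]
Let $S\subset W$ be an embedded symplectic surface which coincides with $\R\times L$ for large $a$. This end is $\jtil$-holomorphic, so $S$ is holomorphic for some admissible $J$. Its components are embedded curves, and (i) follows from Lemma~\ref{nonneg}.

For (ii), suppose that $\ell(L,Q)=0$. Let $\E$ consist of the orbit sets $\beta$ with $\A(\beta)\le C$ and $\ell(\beta,Q)=0$. By \eqref{mono} and Lemma~\ref{nonneg}, $\E$ is closed and contains $\partial v$ for each component $v$ of $S$. Take the genus of $S$ as the genus bound.

We claim that $R_J=W$. If $N_J=\emptyset$, the components of $S$ are free and the claim follows from Lemma~\ref{sweep}.

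Otherwise let $O$ be a component of $W\setminus N_J$. By Lemma~\ref{walls}(iii), $O$ contains one side of a whole component $N$ of the hypersurface $N_J$. This $N$ is filled by an interval of walls asymptotic to some Lyapunov orbit $Y$. Choose one of them, $U$, with coefficient $c\neq0$. The ends of $S$ are trivial, so $U$ is not a component of $S$. A high slice of $U$ winds once around $Y$, and therefore
\[
U\cdot S=\ell(L,Y)>0 .
\]
Let $v$ be a component of $S$ which meets $U$. It is free, since distinct walls are disjoint. By Lemma~\ref{open}(i), immersed free curves near $v$ cover a neighbourhood of a point of $N$. In particular they meet $O$. Lemma~\ref{sweep} gives $O\subset R_J$, and the claim is proved.

Now fix $q\in Q$, and take curves with $\partial u_n\in\E$ through points $(a_n,q)$ with $a_n\to+\infty$. Pass to a limit building, with orbit sets $\beta_0,\dots,\beta_r$ as in \S\ref{ssec_curves}. By \eqref{mono} and Lemma~\ref{nonneg},
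\[
0=\ell(\beta_0,Q)\geq\ell(\beta_1,Q)\geq\dots\geq\ell(\beta_r,Q)\geq0 .
\]
So all these numbers vanish.

No $\beta_j$ contains $Q$. If $Q$ is not short, this follows from the action bound. If $\rho(Q)$ is irrational, it follows because $\ell(\beta_j,Q)$ would be irrational.

Some nonconstant component of an upper level meets $\R\times\{q\}$. It cannot cover the trivial cylinder over $Q$, so it is nontrivial. One of the inequalities above is then strict. This contradiction proves (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BO} M. Boileau and S. Orevkov, \emph{Quasi-positivit\'e d'une courbe analytique dans une boule pseudo-convexe}, C. R. Acad. Sci. Paris 332 (2001).

\bibitem{SFT} F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki and E. Zehnder, \emph{Compactness results in symplectic field theory}, Geom. Topol. 7 (2003).

\bibitem{dPHKS} N. de Paulo, U. Hryniewicz, S. Kim and P. Salom\~ao, \emph{Genus zero transverse foliations for weakly convex Reeb flows on the tight $3$-sphere}, Adv. Math. 457 (2024).

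\bibitem{Dragnev} D. Dragnev, \emph{Fredholm theory and transversality for noncompact pseudoholomorphic maps in symplectizations}, Comm. Pure Appl. Math. 57 (2004).

\bibitem{Eli} Y. Eliashberg, \emph{Legendrian and transversal knots in tight contact $3$-manifolds}, in Topological Methods in Modern Mathematics, Publish or Perish, 1993.

\bibitem{Etnyre} J. Etnyre, \emph{Lectures on open book decompositions and contact structures}, Clay Math. Proc. 5 (2006).

\bibitem{Federer} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{Fried} D. Fried, \emph{The geometry of cross sections to flows}, Topology 21 (1982).

\bibitem{HLS} H. Hofer, V. Lizan and J.-C. Sikorav, \emph{On genericity for holomorphic curves in four-dimensional almost-complex manifolds}, J. Geom. Anal. 7 (1997).

\bibitem{props2} H. Hofer, K. Wysocki and E. Zehnder, \emph{Properties of pseudo-holomorphic curves in symplectisations II}, Geom. Funct. Anal. 5 (1995).

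\bibitem{convex} H. Hofer, K. Wysocki and E. Zehnder, \emph{The dynamics on three-dimensional strictly convex energy surfaces}, Ann. of Math. 148 (1998).

\bibitem{SFS} U. Hryniewicz, \emph{A note on Schwartzman--Fried--Sullivan theory, with an application}, J. Fixed Point Theory Appl. 22 (2020).

\bibitem{HS11} U. Hryniewicz and P. Salom\~ao, \emph{On the existence of disk-like global sections for Reeb flows on the tight $3$-sphere}, Duke Math. J. 160 (2011).

\bibitem{HS26} U. Hryniewicz and P. Salom\~ao, \emph{Right-handedness on strictly convex energy levels and a conjecture of Ghys}, arXiv:2612.41346.

\bibitem{HSS} U. Hryniewicz, P. Salom\~ao and R. Siefring, \emph{Global surfaces of section with positive genus for dynamically convex Reeb flows}, arXiv:2012.12055.

\bibitem{HSS25} U. Hryniewicz, P. Salom\~ao and R. Siefring, \emph{On the knot types of periodic Reeb orbits of dynamically convex contact forms}, arXiv:2512.08190.

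\bibitem{HSW} U. Hryniewicz, P. Salom\~ao and K. Wysocki, \emph{Genus zero global surfaces of section for Reeb flows and a result of Birkhoff}, J. Eur. Math. Soc. 25 (2023).

\bibitem{Oh} Y.-G. Oh, \emph{Higher jet evaluation transversality of $J$-holomorphic curves}, J. Korean Math. Soc. 48 (2011).

\bibitem{Rudolph} L. Rudolph, \emph{Algebraic functions and closed braids}, Topology 22 (1983).

\bibitem{Shev} V. Shevchishin, \emph{Pseudoholomorphic curves and the symplectic isotopy problem}, arXiv:math/0010262.

\bibitem{Sie} R. Siefring, \emph{Relative asymptotic behavior of pseudoholomorphic half-cylinders}, Comm. Pure Appl. Math. 61 (2008).

\bibitem{Smale} S. Smale, \emph{On gradient dynamical systems}, Ann. of Math. 74 (1961).

\bibitem{Thurston} W. Thurston, \emph{A norm for the homology of $3$-manifolds}, Mem. Amer. Math. Soc. 59 (1986), no.~339.

\bibitem{Wendl} C. Wendl, \emph{Automatic transversality and orbifolds of punctured holomorphic curves in dimension four}, Comment. Math. Helv. 85 (2010).

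\end{thebibliography}

\end{document}
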